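\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\sq}{\sqrt{-\Delta}}

\title[Eigenfunctions and Ricci curvature]
{Eigenfunction and spectral multiplier estimates under a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We find, for all $n\ge2$ and $2\le q\le\infty$, the critical exponent in the estimate
\[
\|u\|_{L^q}\le C\lambda^{\sigma}\|u\|_{L^2},\qquad \Delta u+\lambda^2u=0,
\]
on closed $n$-manifolds with normalized volume, when $C$ depends only on a lower bound for the Ricci curvature and on the diameter. For surfaces it is $\max\{\frac23(\frac12-\frac1q),\frac12-\frac2q\}$, and H\"ormander's sup-norm bound holds up to a logarithm, even under collapse. For $n\ge3$ it is the Sobolev exponent $n(\frac12-\frac1q)$, even without collapse.

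As a consequence, every complete surface of nonnegative curvature satisfies the H\"ormander spectral multiplier theorem with the same sharp condition as the Euclidean plane, and its Bochner--Riesz means of order $\delta>\frac12$ are uniformly bounded on $L^1$.
\end{abstract}
\maketitle

\section{Introduction}

The solutions of
\begin{equation}\label{eq:eig}
\Delta u+\lambda^2u=0,\qquad \lambda\ge2,
\end{equation}
on a closed Riemannian manifold $(M,g)$ of dimension $n$ satisfy the estimates
\begin{equation}\label{eq:Lq}
|M|^{-1/q}\|u\|_{L^q}\le C\lambda^{\sigma}|M|^{-1/2}\|u\|_{L^2},\qquad 2\le q\le\infty,
\end{equation}
with $\sigma=\max\{\frac{n-1}2(\frac12-\frac1q),\,n(\frac12-\frac1q)-\frac12\}$. This is due to H\"ormander \cite{Hor} for $q=\infty$ and to Sogge \cite{Sog} in general. The same bounds hold for spectral clusters, that is, for functions whose frequencies lie in an interval of fixed length. In this form they lead to sharp theorems on spectral multipliers \cite{DOS}, \cite{COSY}.

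The constant in \eqref{eq:Lq} depends on the metric, and much work has gone into understanding how. Donnelly \cite{Don} showed that the constant in H\"ormander's estimate is controlled by two-sided bounds on the sectional curvature together with the injectivity radius. Smith \cite{Smi} extended Sogge's theorem to $C^{1,1}$ metrics, while for H\"older metrics the exponents are larger \cite{KST}. Flat surfaces with cone points were treated in \cite{BFM}. On surfaces with boundary, Grieser \cite{Gri} observed that whispering gallery modes violate Sogge's bounds, and Smith and Sogge \cite{SS} proved that the correct exponent there is
\begin{equation}\label{eq:sigma}
\sigma(q):=\max\Bigl\{\frac23\Bigl(\frac12-\frac1q\Bigr),\ \frac12-\frac2q\Bigr\}.
\end{equation}
The two expressions agree at $q=8$.

Many other basic estimates for the Laplacian, on eigenvalues, heat kernels and harmonic functions, require only a lower bound on the Ricci curvature. The heat kernel bounds of Li and Yau \cite{LY} give \eqref{eq:Lq} with a constant depending only on such a bound and on the diameter, but with the Sobolev exponent $\sigma=n(\frac12-\frac1q)$. That exponent holds for every function with frequencies at most $\lambda$, so it makes no use of equation \eqref{eq:eig}. The problem is whether a lower Ricci bound gives anything better. To our knowledge the answer was not known in any dimension $n\ge2$. Parametrix constructions do not apply, since there is no scale on which the metric is uniformly regular.

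In this paper we determine the critical exponent for every $n$ and $q$. Manifolds are smooth, connected, complete and without boundary, $|E|$ denotes Riemannian volume, and $K$ is the Gauss curvature of a surface. We begin with dimension two, where the estimate is local and $M$ need not be compact.

\begin{theorem}\label{the:1}
Let $M$ be a surface with $K\ge-1$, let $\lambda\ge2$, and let $v\in L^2(M)$ belong to the spectral subspace of $\sq$ for the interval $[\lambda-2,\lambda]$. Then for every ball $B$ of radius $1$, every $2\le q\le\infty$ and every $\epsilon>0$,
\begin{equation}\label{eq:main}
\|v\|_{L^q(B)}\le C_\epsilon\,\lambda^{\sigma(q)+\epsilon}\,|B|^{\frac1q-\frac12}\|v\|_{L^2(M)}.
\end{equation}
For $q=\infty$ we have the more precise bound
\begin{equation}\label{eq:mainsup}
\|v\|_{L^\infty(B)}\le C_\epsilon\,\lambda^{\frac12}(\log\lambda)^{\frac12+\epsilon}\,|B|^{-\frac12}\|v\|_{L^2(M)}.
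\end{equation}
The constant $C_\epsilon$ depends only on $\epsilon$.
\end{theorem}

\begin{remark}
No lower bound on the volume or on the injectivity radius is assumed, and no upper bound on the curvature. For example, a single constant serves for the boundaries of all smooth convex bodies in $\mathbb R^3$, however thin. We do not know whether the factor $\lambda^\epsilon$ and the logarithm can be removed in this generality.
\end{remark}

\begin{remark}[The multiplier]
The proof uses a multiplier $\nabla\psi\cdot\nabla u$ of the type introduced by Rellich and Morawetz \cite{Mor}. The usual weights $\psi$ are functions of the distance, and their higher derivatives are not controlled by a lower curvature bound. We take instead the solution of
\[
\Delta\psi-\psi=\lambda^2u^2 .
\]
The resulting inequality is quartic in $u$. Curvature enters it only through Bochner's formula, and with the favourable sign. Weights built from the solution itself are the basis of the interaction Morawetz estimates for the Schr\"odinger equation \cite{CKSTT}, \cite{PV}. Determinants of divergence-free tensors were exploited by Serre \cite{Ser}, and the quantity $|\nabla u|^2+\lambda^2u^2$ that we estimate is the classical $P$-function of Payne and Stakgold (see \cite{Spe}).
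\end{remark}

In higher dimensions the Sobolev exponent cannot be lowered.

\begin{theorem}\label{the:2}
Let $n\ge3$. There exist $c>0$, metrics $g_j$ on $S^n$ with
\[
\Ric_{g_j}\ge0,\qquad \operatorname{diam}(S^n,g_j)\le c^{-1},\qquad \operatorname{vol}(S^n,g_j)\ge c,
\]
and eigenfunctions $u_j$ of $g_j$ with frequencies $\lambda_j\to\infty$, such that
\begin{equation}\label{eq:lower}
\|u_j\|_{L^q}\ge c\Bigl(\frac{\lambda_j}{\log\lambda_j}\Bigr)^{n(\frac12-\frac1q)}\|u_j\|_{L^2}
\qquad\text{for all }2\le q\le\infty .
\end{equation}
\end{theorem}

\begin{remark}
It is known that stable trapping destroys estimates for the spectral measure \cite{GHS}. To prove Theorem \ref{the:2} we produce stable trapping at an arbitrarily small scale while keeping $\Ric\ge0$. We then pass from quasimodes to true eigenfunctions by varying a parameter, in the manner of Hassell \cite{Has}. Our results do not decide what happens for $n\ge3$ under a lower bound on the \emph{sectional} curvature.
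\end{remark}

\subsection{Applications}

Let $\sigma_n(q)$ be the infimum of the exponents $\sigma$ with the following property: for each $D>0$, estimate \eqref{eq:Lq} holds with one constant for all solutions of \eqref{eq:eig} on all closed $n$-manifolds with $\Ric\ge-(n-1)$ and diameter at most $D$.

\begin{corollary}\label{cor:1}
For all $2\le q\le\infty$ we have
\[
\sigma_2(q)=\sigma(q),\qquad \sigma_n(q)=n\Bigl(\frac12-\frac1q\Bigr)\quad\text{for }n\ge3 .
\]
\end{corollary}

When $K\ge0$, Theorem \ref{the:1} can be used at every scale, and this gives information on the operators $F(\sq)$. Gaussian heat kernel bounds yield a multiplier theorem for $F$ with more than $n/2$ derivatives in $L^\infty$, and hence Bochner--Riesz summability on $L^1$ for orders $\delta>n/2$ \cite{DOS}. The sharp Euclidean theorem needs these derivatives only in $L^2$, and gives $\delta>(n-1)/2$. Sharp results of this kind are known on closed manifolds, with constants depending on the metric (see \cite{DOS}, \cite{COSY}), on nontrapping asymptotically conic manifolds \cite{GHS}, and on flat cones \cite{JZZ}. On surfaces, nonnegative curvature alone is sufficient.

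\begin{corollary}\label{cor:2}
Let $M$ be a surface with $K\ge0$. The following statements hold with constants independent of $M$.
\begin{enumerate}
\item[(i)] Let $1\le p\le\frac87$ and $s>2(\frac1p-\frac12)$. For every even $F\in H^s(\mathbb R)$ supported in $[-1,1]$,
\[
\sup_{t>0}\|F(t\sq)\|_{L^p\to L^p}\le C\|F\|_{H^s}.
\]
In particular the Bochner--Riesz means $(1+t^2\Delta)_+^\delta$ are bounded on $L^p$, uniformly in $t$, for $\delta>2(\frac1p-\frac12)-\frac12$.
\item[(ii)] Let $s>1$ and $0\ne\zeta\in C_c^\infty(0,\infty)$. If $F$ is a bounded Borel function on $[0,\infty)$ with $\sup_{t>0}\|\zeta F(t\,\cdot)\|_{H^s}<\infty$, then $F(\sq)$ is of weak type $(1,1)$ and is bounded on $L^p$ for $1<p<\infty$.
\end{enumerate}
\end{corollary}

None of these thresholds for $s$ and $\delta$ can be lowered, even when $M=\mathbb R^2$.

\section{Basic identities}\label{sec:id}

Let $M$ be a surface and let $u\in C_c^\infty(M)$ be real valued. We write
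\[
f=\Delta u+\lambda^2u,\qquad W=|\nabla u|^2,\qquad \rho=\lambda^2u^2,\qquad P=W+\rho,
\]
so that
\begin{equation}\label{eq:lagr}
\dv(u\nabla u)=W-\rho+uf .
\end{equation}
The stress tensor of $u$ and its cofactor are
\[
T=\nabla u\otimes\nabla u-\tfrac12(W-\rho)g,\qquad
T^*=\rho g-T=\tfrac12Pg-\nabla u\otimes\nabla u .
\]
Both have eigenvalues $\frac12P$ and $\frac12(\rho-W)$. Hence, with the Hilbert--Schmidt norm on tensors,
\begin{equation}\label{eq:alg}
4\det T=\rho^2-W^2,\qquad |T^*|^2=\rho^2-2\det T\le P^2,\qquad T^*\ge\tfrac12(\rho-W)g .
\end{equation}
Direct differentiation gives
\begin{equation}\label{eq:divT}
\dv T=f\nabla u .
\end{equation}
The determinant of $T$ has no sign, but its integral is coercive when $K\ge0$, up to terms containing $f$.

\begin{proposition}
We have the identity
\begin{equation}\label{eq:id1}
\int|\nabla P|^2+\int KW^2=8\lambda^2\int\det T+2\int f\,\nabla u\cdot\nabla P-2\lambda^2\int uf\,(P+2W).
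\end{equation}
\end{proposition}

\begin{proof}
Let $H=\nabla^2u$ and
\[
V=\nabla W-2\Delta u\,\nabla u=2(H-(\tr H)g)\nabla u=\nabla P-2f\nabla u .
\]
In dimension two, $H^2-(\tr H)H=-(\det H)g$. Thus $V\cdot\nabla W=-4W\det H$. By Bochner's formula,
\[
\dv V=2|H|^2-2(\tr H)^2+2KW=-4\det H+2KW .
\]
It follows that $\dv(WV)=2V\cdot\nabla W+2KW^2$. Integrating, and using $\nabla W=\nabla P-2\lambda^2u\nabla u$, we get
\[
\int\nabla P\cdot\nabla W=-\int KW^2+2\int f\,\nabla u\cdot\nabla P-4\lambda^2\int ufW .
\]
On the other hand $\Delta\rho=2\lambda^2(W-\rho+uf)$ by \eqref{eq:lagr}, so that
\[
\int\nabla P\cdot\nabla\rho=-\int P\Delta\rho=8\lambda^2\int\det T-2\lambda^2\int ufP .
\]
The sum of the last two identities is \eqref{eq:id1}.
\end{proof}

To bound $\int\det T$ from above we choose the weight
\begin{equation}\label{eq:psi}
\psi=-(1-\Delta)^{-1}\rho,\qquad\text{so that}\qquad \Delta\psi=\psi+\rho .
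\end{equation}
It is smooth and belongs to the $L^2$ domain of $\Delta$. We also set
\[
R=T^*-\nabla^2\psi .
\]

\begin{proposition}
If $K\ge-1$, then $R\in L^2$ and
\begin{equation}\label{eq:mor}
\begin{split}
4\|R\|_2^2+\lambda^{-2}\|\nabla P\|_2^2\le{}&4\|\psi\|_{H^1}^2+\lambda^{-2}\int W^2-8\int f\,\nabla u\cdot\nabla\psi\\
&+2\lambda^{-2}\int f\,\nabla u\cdot\nabla P-2\int uf\,(P+2W).
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
For $h\in C_c^\infty(M)$, Bochner's formula gives $\|\nabla^2h\|_2^2\le\|\Delta h\|_2^2+\|\nabla h\|_2^2$. Since $M$ is complete, $C_c^\infty(M)$ is a core for $\Delta$, and the inequality extends to $h=\psi$. By \eqref{eq:divT},
\[
\int\langle T^*,\nabla^2\psi\rangle=\int\rho\,\Delta\psi+\int f\,\nabla u\cdot\nabla\psi .
\]
We expand $\|R\|_2^2$ and use \eqref{eq:alg} to obtain
\[
\|R\|_2^2+2\int\det T\le\|\Delta\psi-\rho\|_2^2+\|\nabla\psi\|_2^2-2\int f\,\nabla u\cdot\nabla\psi .
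\]
The first two terms on the right add up to $\|\psi\|_{H^1}^2$. Now multiply by $4$ and eliminate $\int\det T$ by means of \eqref{eq:id1}.
\end{proof}

\section{Uniform estimates on surfaces with curvature bounded below}\label{sec:tools}

Let $M$ be a surface with $K\ge-1$. Fix $x_0\in M$ and write $B_r=B(x_0,r)$. In this section and the next, \emph{integrals, norms and kernels refer to the Riemannian measure divided by $|B_1|$}. This does not affect the formulas of Section \ref{sec:id}. The constants implied by $\lesssim$ never depend on $M$, $x_0$ or $\lambda$. By Bishop--Gromov comparison, $B_3$ has measure $\lesssim1$.

We shall use four known consequences of the curvature bound.

\textsc{Heat kernel bound} \cite{LY}. The kernel of $e^{t\Delta}$ satisfies
\begin{equation}\label{eq:heat}
0\le p_t(y,z)\lesssim\max\{t^{-1},1\},\qquad y\in B_3,\ z\in M,\ t>0 .
\end{equation}

\textsc{Gradient bound} \cite[Section 4.7]{BGL}. For real $h\in L^2$ and $0<t\le1$,
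\begin{equation}\label{eq:grad}
|\nabla e^{t\Delta}h|^2\lesssim t^{-1}e^{t\Delta}(h^2).
\end{equation}

\textsc{Sobolev inequality} \cite{SC}. For Lipschitz $h$ supported in $B_3$,
\begin{equation}\label{eq:sob}
\|h\|_2\lesssim\|\nabla h\|_1+\|h\|_1 .
\end{equation}

\textsc{Cutoff functions} \cite[Theorem 6.33]{CC}. There is $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$, $\chi=1$ on $B_1$, and $|\nabla\chi|+|\Delta\chi|\lesssim1$.

The first lemma reduces Theorem \ref{the:1} to a statement about real functions satisfying
\begin{equation}\label{eq:hyp}
u\in C_c^\infty(B_2),\qquad \|u\|_2+\lambda^{-1}\|f\|_2+\lambda^{-2}\|f\|_\infty\le1 .
\end{equation}

\begin{lemma}\label{lem:cut}
Let $v$ be as in Theorem \ref{the:1}, real valued, with $\|v\|_2=1$. Then $u=c\chi v$ satisfies \eqref{eq:hyp} for an absolute constant $c>0$.
\end{lemma}

\begin{proof}
A function $h$ with frequencies at most $\lambda$ can be written as $h=e^{\Delta/\lambda^2}\tilde h$ with $\|\tilde h\|_2\le e\|h\|_2$. Therefore $h$ is smooth, and \eqref{eq:heat}, \eqref{eq:grad} give $|h|+\lambda^{-1}|\nabla h|\lesssim\lambda\|h\|_2$ on $B_3$. We apply this to $v$ and to $(\Delta+\lambda^2)v$. Since $\|\nabla v\|_2\le\lambda$ and $\|(\Delta+\lambda^2)v\|_2\le4\lambda$, the claim follows from
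\[
(\Delta+\lambda^2)(\chi v)=\chi(\Delta+\lambda^2)v+2\nabla\chi\cdot\nabla v+v\Delta\chi.\qedhere
\]
\end{proof}

The second lemma is a logarithmic inequality of Brezis--Gallouet type \cite{BG}.

\begin{lemma}
If $u$ satisfies \eqref{eq:hyp}, then
\begin{equation}\label{eq:BG}
\|P\|_\infty\lesssim(\log\lambda)^{1/2}\|P\|_{H^1}+\lambda^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $t=\frac12\lambda^{-2}$ and write
\[
u=e^{t\Delta}u-\int_0^te^{s\Delta}(f-\lambda^2u)\,ds .
\]
This gives $\|u\|_\infty\le2\sup_{B_2}|e^{t\Delta}u|+1$ and, by \eqref{eq:grad}, $\|\nabla u\|_\infty\lesssim\lambda(\|u\|_\infty+1)$. Since $\lambda^2|e^{t\Delta}u|^2\le e^{t\Delta}P$, we obtain
\[
\|P\|_\infty\lesssim\sup_{B_2}e^{t\Delta}P+\lambda^2 .
\]
For $y\in B_2$ we have $e^{t\Delta}P(y)\le\|(1-\Delta)^{-1/2}p_t(y,\cdot)\|_2\|P\|_{H^1}$, and by \eqref{eq:heat}
\[
\|(1-\Delta)^{-1/2}p_t(y,\cdot)\|_2^2=\int_0^\infty e^{-s}p_{s+2t}(y,y)\,ds\lesssim\log\lambda.\qedhere
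\]
\end{proof}

\section{Proof of Theorem \ref{the:1}}

We estimate the right side of \eqref{eq:mor} by a subquadratic power of $\|P\|_\infty$, and then close the argument with \eqref{eq:BG}.

\subsection{Notations}

Throughout this section $u$ satisfies \eqref{eq:hyp}, and we put
\[
N=\lambda^{-1}\|P\|_\infty+\lambda^2\log\lambda,\qquad
Y=\bigl(\|R\|_2^2+\lambda^{-2}\|\nabla P\|_2^2\bigr)^{1/2}.
\]
Both quantities are finite. From the definitions and from \eqref{eq:lagr} we have
\begin{equation}\label{eq:basic}
\lambda^2\lesssim N,\qquad |u\nabla u|\le\frac{P}{2\lambda}\le N,\qquad \int P\lesssim\lambda^2 .
\end{equation}

\subsection{Estimate of the lower order terms}

By the maximum principle and \eqref{eq:heat},
\[
0\le e^{t\Delta}\rho\lesssim\min\bigl\{\lambda N,\ \lambda^2\max\{t^{-1},1\}\bigr\}\quad\text{on }M .
\]
We split the integral $-\psi=\int_0^\infty e^{-t}e^{t\Delta}\rho\,dt$ at $t=1/\lambda$ and find
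\begin{equation}\label{eq:psibd}
\|\psi\|_\infty\lesssim N,\qquad \|\psi\|_{H^1}^2=-\int\rho\psi\lesssim\lambda^2N .
\end{equation}
Next, \eqref{eq:hyp}, \eqref{eq:basic} and $P\le\lambda N$ give
\[
\lambda^{-2}\int W^2+\int|uf|P+\lambda^{-2}\int f^2W\lesssim\lambda^2N .
\]
We apply Young's inequality to the term $\int f\,\nabla u\cdot\nabla P$ in \eqref{eq:mor}, and the Cauchy--Schwarz inequality to the term containing $\nabla\psi$. The result is
\begin{equation}\label{eq:Y}
Y^2\lesssim\lambda^2N+\lambda\Bigl(\int P|\nabla\psi|^2\Bigr)^{1/2}.
\end{equation}

\subsection{Estimate of the gradient of the weight}

By \eqref{eq:alg}, $\nabla^2\psi\ge\frac12(\rho-W)g-R$. Thus $\psi$ is convex up to an error in $L^2$ and a term which can be integrated by parts. This gives much better integrability of $\nabla\psi$ than equation \eqref{eq:psi} alone.

\begin{lemma}
For every $2\le p<\infty$,
\begin{equation}\label{eq:gradpsi}
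\int P|\nabla\psi|^p+\|\nabla\psi\|_{L^{2p+2}(B_2)}^{p+1}\le C_p(N+Y)^{p+1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $m=(|\nabla\psi|^2+\Lambda^2N^2)^{1/2}$, where $\Lambda\ge1$ will be chosen depending only on $p$. We have
\begin{equation}\label{eq:dm}
|\nabla m|\le|\nabla^2\psi|\le P+|R| .
\end{equation}
By \eqref{eq:psi} and the lower bound on $\nabla^2\psi$,
\[
\begin{split}
\dv(m^p\nabla\psi)&=m^p(\rho+\psi)+p\,m^{p-2}\,\nabla^2\psi(\nabla\psi,\nabla\psi)\\
&\ge m^p\rho+\tfrac p2(\rho-W)m^{p-2}|\nabla\psi|^2-(|\psi|+p|R|)m^p .
\end{split}
\]
Since $\rho=\frac12P+\frac12(\rho-W)$, this can be written as
\begin{equation}\label{eq:point}
\tfrac12Pm^p\le\dv(m^p\nabla\psi)+(W-\rho)h+(|\psi|+p|R|)m^p,
\end{equation}
where $h=\frac12m^p+\frac p2m^{p-2}|\nabla\psi|^2$. There is a constant $c_p\ge1$, independent of $\Lambda$, such that $|h|\le c_pm^p$ and $|\nabla h|\le c_pm^{p-1}(P+|R|)$. By \eqref{eq:lagr} and the bound $|u\nabla u|\le m/\Lambda$,
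\[
\int(W-\rho)h=-\int u\nabla u\cdot\nabla h-\int ufh
\le\frac{c_p}\Lambda\int_{B_2}m^p(P+|R|)+c_p\int|uf|m^p .
\]
We choose $\Lambda=8c_p$. In the last term we use
\[
c_p|uf|\le\tfrac18P+2c_p^2\lambda^{-2}f^2,\qquad \lambda^{-2}f^2\le\lambda^2\lesssim m .
\]
From now on the implied constants may depend on $p$.

Let $0\le\eta\le1$ be a Lipschitz function supported in $B_3$, with $\eta=1$ on $B_2$ and $|\nabla\eta|\le2$. We multiply \eqref{eq:point} by $\eta^{p+1}$ and integrate. The terms containing $Pm^p$ on the right are absorbed on the left, and $|\psi|\lesssim m$ by \eqref{eq:psibd}. Thus
\begin{equation}\label{eq:J}
\int Pm^p\lesssim\int(\eta m)^p(m+|R|).
\end{equation}
Set $X=\|\eta m\|_{2p+2}$, which is finite. We apply \eqref{eq:sob} to $(\eta m)^{p+1}$ and use \eqref{eq:dm}, \eqref{eq:J} and H\"older's inequality on $B_3$:
\[
X^{p+1}+\int Pm^p\lesssim\int(\eta m)^p(m+|R|)\lesssim X^p\bigl(\|m\|_{L^2(B_3)}+\|R\|_2\bigr).
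\]
By \eqref{eq:psibd}, $\|m\|_{L^2(B_3)}\lesssim N+\lambda N^{1/2}\lesssim N$. Hence $X\lesssim N+Y$, and \eqref{eq:gradpsi} follows.
\end{proof}

\subsection{The \texorpdfstring{$L^\infty$}{sup-norm} estimate}

From \eqref{eq:Y}, \eqref{eq:gradpsi} with $p=2$, and $\lambda\lesssim N^{1/2}$ we get
\[
Y^2\lesssim N^2+N^{1/2}(N+Y)^{3/2},
\]
which implies
\begin{equation}\label{eq:YN}
Y\lesssim N .
\end{equation}
Write $N=\lambda^2\nu$, so that $\nu\ge\log\lambda$. For $p\ge2$, H\"older's inequality, \eqref{eq:gradpsi} and \eqref{eq:YN} give
\[
\int P|\nabla\psi|^2\le\Bigl(\int P\Bigr)^{1-\frac2p}\Bigl(\int P|\nabla\psi|^p\Bigr)^{\frac2p}\lesssim\lambda^6\nu^{2+\frac2p}.
\]
Returning to \eqref{eq:Y}, we find $Y^2\lesssim\lambda^4\nu^{1+1/p}$. Since $\|P\|_2^2\lesssim\lambda^3N$, it follows that $\|P\|_{H^1}^2\lesssim\lambda^6\nu^{1+1/p}$. Now \eqref{eq:BG} yields
\[
\nu\lesssim(\log\lambda)^{\frac12}\,\nu^{\frac12+\frac1{2p}}+\log\lambda,
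\qquad\text{hence}\qquad \nu\lesssim(\log\lambda)^{\frac p{p-1}} .
\]
Taking $p$ large, and recalling that $\lambda^2u^2\le\lambda N$, we obtain for every $\epsilon>0$
\begin{equation}\label{eq:sup}
N\lesssim\lambda^2(\log\lambda)^{1+2\epsilon},\qquad
\|u\|_\infty\lesssim\lambda^{\frac12}(\log\lambda)^{\frac12+\epsilon}.
\end{equation}

\subsection{The \texorpdfstring{$L^8$}{L8} estimate}

By \eqref{eq:lagr} and \eqref{eq:psi},
\[
P=\dv Z-2\psi-uf,\qquad Z=2\nabla\psi+u\nabla u .
\]
We multiply by $P^3$ and integrate. With $I=\|P\|_4$ this gives
\[
I^4=-3\int P^2\,\nabla P\cdot Z-\int P^3(2\psi+uf).
\]
By \eqref{eq:basic}, \eqref{eq:gradpsi} and \eqref{eq:YN}, we have $\|\nabla P\|_2\lesssim\lambda N$ and $\|Z\|_{L^p(B_2)}\lesssim N$ for each $p<\infty$. For $p>2$ we write $P^2\le(\lambda N)^{4/p}P^{2-4/p}$ and apply H\"older's inequality with exponents $\frac{2p}{p-2}$, $2$ and $p$. We obtain
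\[
I^4\lesssim(\lambda N)^{1+\frac4p}\,N\,I^{2-\frac4p}+\bigl(N+\lambda^2\|u\|_\infty\bigr)I^3 .
\]
Inserting \eqref{eq:sup} and taking $p$ large, we conclude that $I\lesssim\lambda^{\frac52+2\epsilon}$. Since $\lambda^2\|u\|_8^2\le I$,
\begin{equation}\label{eq:L8}
\|u\|_8\lesssim\lambda^{\frac14+\epsilon}.
\end{equation}

\subsection{Conclusion of the proof}

The function $\sigma(q)$ is affine in $1/q$ for $2\le q\le8$ and for $8\le q\le\infty$, with $\sigma(2)=0$, $\sigma(8)=\frac14$ and $\sigma(\infty)=\frac12$. Thus \eqref{eq:hyp}, \eqref{eq:sup}, \eqref{eq:L8} and H\"older's inequality give $\|u\|_q\lesssim\lambda^{\sigma(q)+\epsilon}$ for all $q\ge2$. We apply Lemma \ref{lem:cut} to the real and imaginary parts of $v$, and return to the Riemannian measure. This proves \eqref{eq:main} and \eqref{eq:mainsup}. \qed

\section{Proof of Theorem \ref{the:2}}

We first construct a metric on $\mathbb R^n$ with $\Ric\ge0$, a conical end and exponentially accurate quasimodes. A small copy of it is then placed inside a closed manifold.

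\subsection{Choice of the metric}

Start from $g_0=dr^2+\alpha(r)^2g_{S^{n-1}}$ on $\mathbb R^n$, where $\alpha$ is smooth and concave, $\alpha=\sin r$ near $0$, and $\alpha'=\kappa\in(0,1)$ for large $r$. This metric has nonnegative sectional curvature, is conical at infinity, and is round near the origin.

Let $d=n-2\ge1$. Near the origin take stereographic coordinates $(x_1,x')\in\mathbb R\times\mathbb R^{n-1}$, and put $x_2=|x'|$ and $x=(x_1,x_2)$. For $x$ in a small disc $U$ with centre $y$, whose closure lies in $\{x_2>0\}$, the metric $g_0$ has the form
\begin{equation}\label{eq:warp}
e^{2\phi(x)}(dx_1^2+dx_2^2)+e^{2h(x)}g_{S^d}
\end{equation}
with smooth functions $\phi=\phi_0$ and $h=h_0$. Denote by $\partial$ and $\Delta_0$ the Euclidean gradient and Laplacian in $x$. The Ricci tensor of any metric \eqref{eq:warp} is block diagonal. Its matrix in the $x$ variables is
\begin{equation}\label{eq:ric1}
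-(\Delta_0\phi)\,\mathrm{Id}-d\bigl(\partial^2h+\partial h\otimes\partial h-\partial\phi\otimes\partial h-\partial h\otimes\partial\phi+(\partial\phi\cdot\partial h)\,\mathrm{Id}\bigr),
\end{equation}
and its value on unit vectors tangent to $S^d$ is
\begin{equation}\label{eq:ric2}
(d-1)e^{-2h}-e^{-2\phi}\bigl(\Delta_0h+d|\partial h|^2\bigr).
\end{equation}

\begin{lemma}\label{lem:well}
There are smooth functions $\phi,h$, equal to $\phi_0,h_0$ outside a compact subset of $U$, and a closed disc $U_0\subset U$ centred at $y$, such that \eqref{eq:warp} has positive Ricci curvature and $h(y)>\max_{\partial U_0}h$.
\end{lemma}

\begin{proof}
For small $\epsilon>0$ let
\[
\varrho=(\epsilon^2+|x-y|^2)^{1/2},\qquad \ell=1+\log(\varrho/\epsilon)\ge1 .
\]
We have $|\partial\varrho|\le1$, $|\partial\ell|\le\varrho^{-1}$, $|\partial^2\varrho|\lesssim\varrho^{-1}$, $|\partial^2\ell|\lesssim\varrho^{-2}$, and
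\begin{equation}\label{eq:laps}
\Delta_0\ell=\frac{2\epsilon^2}{\varrho^4}\ge0,\qquad
\Delta_0\varrho\ge\frac1\varrho,\qquad
\Delta_0(\ell^2)\ge\frac{4\epsilon^2+2|x-y|^2}{\varrho^4}\ge\frac2{\varrho^2}.
\end{equation}
Fix $\chi\in C_c^\infty(U)$ equal to $1$ near $y$, and set
\[
h=h_0-\epsilon\chi\,(a\ell+b\varrho),\qquad \phi=\phi_0-c\,\epsilon\chi\,\ell^2 .
\]
The positive constants $a,b,c$ are chosen in this order, and $\epsilon$ is chosen last. We take $a$ with $a\log\sqrt2>\sup_U|\partial h_0|$. Then the required inequality for $h$ holds with $U_0=\{|x-y|\le\epsilon\}$.

As $\epsilon\to0$, the differences $h-h_0$ and $\phi-\phi_0$ tend to zero uniformly. On the set $\varrho\ge\epsilon^{1/3}$ so do their first and second derivatives. Since $\Ric_{g_0}=(n-1)g_0$ over $U$, the Ricci curvature remains positive on that set.

On the set $\varrho\le\epsilon^{1/3}$ we have, for small $\epsilon$, $\chi=1$ and
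\[
|\partial(h-h_0)|\le\frac{2a\epsilon}\varrho\le2a,\qquad
|\partial^2(h-h_0)|\lesssim\frac{a\epsilon}{\varrho^2},\qquad
|\partial(\phi-\phi_0)|\le\frac{2c\epsilon\ell}{\varrho}.
\]
Below, $C_a$ is independent of $b$, $c$ and $\epsilon$. By \eqref{eq:laps},
\[
\Delta_0h+d|\partial h|^2\le\Delta_0h_0+d|\partial h_0|^2-(b-C_a)\frac\epsilon\varrho .
\]
If $b\ge C_a$, then \eqref{eq:ric2} is at least $n-1-o(1)$. Again by \eqref{eq:laps}, the matrix \eqref{eq:ric1} exceeds its value for $g_0$ by at least
\[
\frac{\epsilon}{\varrho^2}\bigl(2c-C_a-C_a\,c\,\varrho\ell\bigr)\,\mathrm{Id}.
\]
Since $\varrho\ell\to0$ uniformly on the set considered, this is nonnegative if $c\ge C_a$ and $\epsilon$ is small.
\end{proof}

We fix the resulting metric $g$ on $\mathbb R^n$. It satisfies $\Ric_g\ge0$.

\subsection{Construction of the quasimodes}

Let $\Theta$ be a spherical harmonic on $S^d$ with large eigenvalue $\mu^2$. On functions $w(x)\Theta$ the Dirichlet form is
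\[
\int|\nabla w|^2+\mu^2e^{-2h}w^2,
\]
where the gradient and the measure in $x$ do not depend on $\mu$. Let $w$ be its normalized Dirichlet ground state on $U_0$, with eigenvalue $k^2$. Test functions supported near a maximum point of $h$ show that
\[
k^2=\mu^2\Bigl(\min_{U_0}e^{-2h}+o(1)\Bigr),\qquad \mu\to\infty .
\]
By Lemma \ref{lem:well}, $\mu^2e^{-2h}-k^2\gtrsim\mu^2$ on a fixed collar of $\partial U_0$. Let $0\le\theta\le1$ be smooth, equal to $0$ off the collar and to $1$ near $\partial U_0$. Testing the equation for $w$ with $e^{2\tau\mu\theta}w$ gives Agmon's identity
\[
\int|\nabla(e^{\tau\mu\theta}w)|^2+\bigl(\mu^2e^{-2h}-k^2-\tau^2\mu^2|\nabla\theta|^2\bigr)e^{2\tau\mu\theta}w^2=0 .
\]
For a small fixed $\tau>0$, it shows that the $H^1$ norm of $w$ on a fixed neighbourhood of $\partial U_0$ is $O(\mu e^{-\tau\mu})$. We cut $w$ off in this neighbourhood.

After multiplying $g$ by a constant, we have the following. The manifold $(\mathbb R^n,g)$ is the union of a compact core $\mathcal C$ and an end $\{t\ge1\}$, on which $g=dt^2+\kappa^2t^2g_{S^{n-1}}$. For some $\gamma>0$ and a sequence $k\to\infty$, there are smooth functions $\varphi_k\neq0$, supported in the interior of $\mathcal C$, with
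\begin{equation}\label{eq:quasi}
\|(\Delta+k^2)\varphi_k\|_2\le e^{-\gamma k}\|\varphi_k\|_2 .
\end{equation}

\subsection{The closed manifolds}

Fix a smooth concave function $\beta$ on $[0,3]$, with $\beta=\kappa t$ on $[0,1]$ and $\beta=3-t$ near $3$. The metric $dt^2+\beta^2g_{S^{n-1}}$ has nonnegative sectional curvature and one singular point, at $t=0$. For small $s>0$ we replace the region $\{t\le s\}$ by $(\mathcal C,s^2g)$. This gives smooth metrics $g_s$ on $S^n$ with $\Ric\ge0$, bounded diameter, and volume bounded below. In what follows, a set $\{t\le r\}$ is understood to include the core.

Given $k$ in the sequence, let
\[
s_0=e^{-\gamma k/(2n)},\qquad s_0\le s\le2s_0 .
\]
The region $\{t\le3s_0\}$ of $g_s$ is isometric to the region $\{t\le3s_0/s\}$ of $(\mathbb R^n,s^2g)$. We parametrize the latter by $\{t\le3\}\subset\mathbb R^n$, using diffeomorphisms that depend only on $s/s_0$, are smooth in this parameter, and equal $t\mapsto s_0t/s$ near $t=3$. In this way $g_s$ becomes a smooth family on a fixed manifold. The tensor $s\,\partial_sg_s$ is supported in $\{t\le3s_0\}$, and its norm with respect to $g_s$ is bounded independently of $k$.

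Let $E_j(s)$ be the ordered eigenvalues of $g_s$. They are Lipschitz in $s$. By first order perturbation theory \cite{Kato}, for almost every $s$ the derivative $E_j'(s)$ equals the derivative of the Rayleigh quotient at some normalized eigenfunction $u$ with eigenvalue $E_j(s)$. If $|s^2E_j-k^2|<1$, Caccioppoli's inequality then gives
\begin{equation}\label{eq:had}
|sE_j'|\lesssim\int_{t\le3s_0}\bigl(|\nabla u|^2+E_ju^2\bigr)\lesssim E_j\int_{t\le4s_0}u^2 .
\end{equation}

\subsection{Conclusion of the proof}

We claim that, for a small $c_0>0$ and all large $k$, some $g_s$ with $s_0\le s\le2s_0$ has a normalized eigenfunction $u$, of frequency $\lambda$, such that
\begin{equation}\label{eq:claim}
|s^2\lambda^2-k^2|<1,\qquad \int_{t\le4s_0}u^2\ge c_0 .
\end{equation}
Suppose not, and let $G_j=s^2E_j$. If $c_0$ is small, \eqref{eq:had} implies $sG_j'\ge G_j\ge1$ almost everywhere on the set $\{|G_j-k^2|<1\}$. So $G_j$ can pass through $(k^2-1,k^2+1)$ only upwards, and hence at most once. In particular the set $\{|G_j-k^2|\le e^{-\gamma k}\}$ has measure at most $2e^{-\gamma k}$ with respect to $ds/s$.

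By \eqref{eq:quasi} these sets cover $[s_0,2s_0]$. The curvature and diameter bounds give $E_j(s)\gtrsim j^{2/n}$ for the nonzero eigenvalues \cite{LY}, so at most $C(k/s_0)^n$ of the sets are nonempty. Therefore
\[
\log2\lesssim(k/s_0)^ne^{-\gamma k}=k^ne^{-\gamma k/2},
\]
which is false for large $k$. This proves the claim.

The set $\{t\le4s_0\}$ has volume $\lesssim s_0^n$. By \eqref{eq:claim} and H\"older's inequality, $\|u\|_q\gtrsim s_0^{-n(\frac12-\frac1q)}$. Finally $\lambda\simeq k/s_0$ and $\log\lambda\simeq k$, so that $s_0^{-1}\simeq\lambda/\log\lambda$. This is \eqref{eq:lower}. \qed

\section{Proof of the Corollaries}

\begin{proof}[Proof of Corollary \ref{cor:1}]
For $n\ge3$, the upper bound is the consequence of \cite{LY} recalled in the Introduction, and the lower bound is Theorem \ref{the:2}. For $n=2$, Bishop--Gromov comparison shows that $M$ is covered by $C(D)$ unit balls, each of area comparable to $|M|$. Thus Theorem \ref{the:1} gives $\sigma_2(q)\le\sigma(q)$. Zonal harmonics on the round sphere show that $\sigma_2(q)\ge\frac12-\frac2q$.

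For the remaining lower bound we smooth out the double of Grieser's example \cite{Gri}. Let $m$ be a large integer and $\delta=m^{-2/3}$. Consider the metric $dr^2+a(r)^2d\theta^2$, $|r|\le1$, where $a$ is smooth, even and concave, and $a=1-|r|$ for $|r|\ge\delta$. This is a smooth sphere with $K\ge0$, whose area and diameter are comparable to $1$. Let $u$ be the lowest eigenfunction of the form $w(r)e^{im\theta}$. A test function supported in $\delta\le r\le2\delta$ shows that $\lambda^2\le m^2+Cm^{4/3}$. Since $a\le1-|r|$, we have $a^{-2}\ge1+2|r|$. Hence $\lambda\ge m$ and
\[
\int|r|\,|u|^2\lesssim\delta\int|u|^2 .
\]
So half of the $L^2$ mass of $u$ lies in a set of area $\lesssim\delta$, and $\|u\|_q\gtrsim\lambda^{\frac23(\frac12-\frac1q)}\|u\|_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:2}]
We use the finite propagation speed argument of \cite{GHS}, \cite{COSY}.

(i) The condition $K\ge0$ is scale invariant, so we may take $t=1$. Put $\sigma=\sigma(p')=2(\frac1p-\frac12)-\frac12$, and fix $0<\epsilon<\frac12$ with $\gamma:=s-\sigma-\frac12-\epsilon>0$. Let $r\ge1$, and let $h$ be supported in a ball $B$ of radius $r$. We apply Theorem \ref{the:1} to the metric $r^{-2}g$. By duality, for $I_k=[\frac{k-1}r,\frac kr)$ and $k\ge1$,
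\[
\|\mathbf 1_{I_k}(\sq)h\|_2\lesssim k^{\sigma+\epsilon}|B|^{\frac12-\frac1p}\|h\|_p .
\]
For a smooth function $G$ we have $\sup_{I_k}|G|^2\lesssim\int_{I_k}(r|G|^2+r^{-1}|G'|^2)\,d\tau$. Also $k\le r(1+\tau)$ for $\tau\in I_k$, and $\sigma+\epsilon\le1$. Orthogonality then gives
\begin{equation}\label{eq:planch}
\|G(\sq)h\|_2\lesssim r^{\sigma+\epsilon+\frac12}\,\bigl\|(1+|\tau|)(|G|+r^{-1}|G'|)\bigr\|_{L^2(\mathbb R)}\,|B|^{\frac12-\frac1p}\|h\|_p .
\end{equation}

Let $F=\sum_{j\ge0}F_j$ be a Littlewood--Paley decomposition, with $F_j$ even and $\widehat F_j$ supported in $[-2^j,2^j]$. Take $G=F_j$ and $r=2^j$ in \eqref{eq:planch}. The $L^2(\mathbb R)$ norm appearing there is
\[
\lesssim2^{-js}\bigl(\|F\|_{H^s}+\|\tau F\|_{H^s}\bigr)\lesssim2^{-js}\|F\|_{H^s}.
\]
By finite propagation speed, $F_j(\sq)h$ is supported in the closed concentric ball of radius $2r$. H\"older's inequality and volume doubling give
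\[
\|F_j(\sq)h\|_p\lesssim2^{-\gamma j}\|F\|_{H^s}\|h\|_p .
\]
We can cover $M$ by balls of radius $r$ whose doubles have bounded overlap, so the same bound holds for all $h\in L^p$. Summing over $j$ proves the first statement. The second follows because $(1-\tau^2)_+^\delta\in H^s$ for $s<\delta+\frac12$.

When $p=1$, only the terms with $2^j\ge r$ contribute to the kernel $\mathcal K$ of $F(\sq)$ at distances greater than $r$. Hence we also have
\begin{equation}\label{eq:tail}
\sup_y\int_{\operatorname{dist}(x,y)>r}|\mathcal K(x,y)|\,dx\lesssim r^{-\gamma}\|F\|_{H^s},\qquad r>0 .
\end{equation}

(ii) The projection onto $\ker\Delta$ is zero or the mean value, so we may assume $F(0)=0$. The hypothesis does not depend on the choice of $\zeta$. Using a dyadic partition of unity, write $F(\tau)=\sum_{l\in\mathbb Z}G_l(2^{-l}\tau)$, where the $G_l$ are even, supported in $\frac14\le|\tau|\le1$, and bounded in $H^s$. Let $\mathcal K_l$ be the kernel of $G_l(2^{-l}\sq)$.

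This operator is the composition of $e^{t\Delta}$, $t=4^{-l}$, with an operator that is uniformly bounded on $L^1$, by (i) applied to $G_l(\tau)e^{\tau^2}$. Since $K\ge0$, \eqref{eq:grad} holds for all $t>0$ by scaling. By duality it gives $\|p_t(\cdot,y)-p_t(\cdot,y')\|_1\lesssim t^{-1/2}r$, where $r=\operatorname{dist}(y,y')$. Combining this with the rescaled form of \eqref{eq:tail}, we get
\[
\sum_l\int_{\operatorname{dist}(x,y)>2r}|\mathcal K_l(x,y)-\mathcal K_l(x,y')|\,dx
\lesssim\sum_l\min\{2^lr,(2^lr)^{-\gamma}\}\lesssim1 .
\]
This is H\"ormander's integral condition. As $F(\sq)$ is bounded on $L^2$ and $M$ is doubling, the Calder\'on--Zygmund theorem \cite{CW} gives the weak type $(1,1)$ bound. The $L^p$ bounds follow by interpolation and duality.
\end{proof}

\end{document}
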